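\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sq{\operatorname{Sq}^1}
\newcommand\cohom{\operatorname{H}}
\newcommand\vH{\overline{\operatorname{H}}{}}
\newcommand\TOP{\mathrm{TOP}}
\newcommand\De{\Delta}
\newcommand\Ga{\Gamma}
\newcommand\La{\Lambda}
\newcommand\Si{\Sigma}
\newcommand\pa{\partial}
\newcommand\cW{\mathcal W}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Residual finiteness and virtual triangulability]{Aspherical manifolds
with residually finite group that are not virtually triangulable\\
(On a conjecture of A. Verjovsky)}
\author{Claude}
\date{Autonomous unpublished manuscript}

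\begin{abstract}
In every sufficiently large dimension, we construct a closed aspherical
manifold with residually finite fundamental group, no finite cover of which is
homotopy equivalent to a closed triangulable manifold. The inverse limit of its
finite covers is a solenoid without differentiable structure, as conjectured by
Verjovsky. The proof relies on the congruence subgroup property over $\Z[1/2]$,
the Kirby--Siebenmann class and the reflection trick.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed aspherical topological manifold whose fundamental group
$\pi$ is residually finite. The inverse limit of the finite pointed covers of
$M$ is the compact space
$$
 \Si_M=(\widetilde M\times\widehat\pi)/\pi\,,
$$
where $\widetilde M$ is the universal cover and $\widehat\pi$ is the profinite
completion. It is a bundle of Cantor sets over $M$, laminated by copies of
$\widetilde M$, and thus a {\it solenoidal manifold} in the sense of D. Sullivan
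\cite{Sullivan}. A {\it differentiable structure} on $\Si_M$ is an atlas whose
changes of charts are smooth along the leaves, with derivatives that are
transversally continuous. Such a structure exists as soon as one finite cover of
$M$ is smoothable.

The manifold $M$ itself need not be smoothable. In \cite{DavisHausmann},
M. Davis and J.-C. Hausmann produced aspherical manifolds without smooth or PL
structure, and M. Davis and T. Januszkiewicz \cite{DJ} found a four-dimensional
one which is not {\it triangulable}, that is, not homeomorphic to a simplicial
complex. After C. Manolescu had disproved the triangulation conjecture
\cite{Manolescu}, M. Davis, J. Fowler and J.-F. Lafont \cite{DFL} obtained
non-triangulable aspherical manifolds in all dimensions $n\geq 6$. More recently
D. Groves, J.-F. Lafont, J. F. Manning and L. Ruffoni \cite{GLMR} showed that
such manifolds can have residually finite fundamental group, and they asked
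whether their examples have a triangulable finite cover.

The obstructions involved here are cohomology classes with torsion coefficients,
and such classes tend to disappear in finite covers. They always do when $\pi$
is {\it good} in the sense of J.-P. Serre, that is, when $\pi$ and
$\widehat\pi$ have the same cohomology with finite coefficients. In that case,
in dimension at least five, $M$ has a finite cover which is a PL manifold.
Nevertheless A. Verjovsky made the following prediction in his survey
\cite[Section 3]{Verjovsky}.

\begin{conj}\label{conjecture}
{\bf (The Verjovsky conjecture)}
There is a non-triangulable closed aspherical manifold $M$, with residually
finite fundamental group, such that $\Si_M$ has no differentiable structure.
\end{conj}

The reason suggested in \cite{Verjovsky} is that the leaves themselves might
fail to be triangulable. This cannot happen in dimension at least five, since
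contractible manifolds are then smoothable \cite{KS}. The obstruction has to
come from the way the leaves fit together.

We shall prove Conjecture \ref{conjecture} in a stronger form (Theorems
\ref{main} and \ref{solenoid}): in every sufficiently large dimension, $M$ can
be chosen so that {\it no finite cover of $M$ is homotopy equivalent to a closed
triangulable manifold}. We have not tried to lower the dimension, and our method
says nothing about the particular manifolds of \cite{GLMR}.

Classes that survive in every finite cover are known to exist on arithmetic
groups, by the work of P. Deligne \cite{Deligne}, J. Millson \cite{Millson} and
R. Hill \cite{Hill}. One such class is not enough to prevent triangulations. We
need a class of degree four whose {\it Bockstein} survives. We obtain it by
gluing congruence subgroups along a tree, so as to impose the relations
$x_1+x_2=x_1+x_3=x_2+x_3=0$ in all finite covers at once. The class is then
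realized as the Kirby--Siebenmann class of an aspherical manifold with
triangulable boundary, to which the reflection trick of M. Davis applies.

\section{The triangulation obstruction}

We collect here the facts on topological manifolds that will be needed. A stable
topological bundle $\eta$ over a space $X$ has a Kirby--Siebenmann class
$\De(\eta)\in\cohom^4(X,\Z/2)$, pulled back from $B\TOP$. This class is additive
under Whitney sums and vanishes on PL bundles and on vector bundles \cite{KS}.
For a manifold $M$, we write $\De(M)$ for the class of the tangent microbundle.
It is compatible with covering maps and with restriction to open subsets and to
the boundary.

Let $\Theta$ be the homology cobordism group of homology $3$-spheres and let
$\mu:\Theta\to\Z/2$ be the Rokhlin homomorphism, which is onto. We denote by
$$
 \beta:\cohom^4(X,\Z/2)\longrightarrow\cohom^5(X,\ker\mu)
$$
the associated Bockstein map. Recall that $\Sq$ is the Bockstein map of the
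extension $\Z/2\to\Z/4\to\Z/2$. The first part of the next theorem is due to
D. Galewski and R. Stern \cite{GS} and to T. Matumoto \cite{Matumoto}. The second
part follows from the first and from \cite{Manolescu}, see \cite[Section 1]{DFL}.

\begin{theorem}\label{GSM}
Let $M$ be a compact topological manifold of dimension at least $7$, possibly
with boundary.
\begin{enumerate}
\item $M$ is triangulable if and only if $\beta\De(M)=0$. In particular, $M$ is
triangulable if $\De(M)$ is the reduction of an integral class.
\item If $M$ is closed and triangulable, then $\Sq\De(M)=0$.
\end{enumerate}
\end{theorem}

The second obstruction only depends on the homotopy type.

\begin{proposition}\label{homotopy}
If $h:M'\to M$ is a homotopy equivalence of closed manifolds, then
$\Sq\De(M')=h^*\Sq\De(M)$.
\end{proposition}

\begin{proof}
By uniqueness of the Spivak fibration, the difference of the tangent bundle of
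$M'$ and the pull-back of that of $M$ is stably fibre homotopy trivial. Hence
$\De(M')-h^*\De(M)$ is pulled back from $\cohom^4(G/\TOP,\Z/2)$. The $4$-type of
$G/\TOP$ is $K(\Z/2,2)\times K(\Z,4)$ (see \cite{KS,MM}). Thus this group is
spanned by a square and by the reduction of an integral class, and $\Sq$ kills
both.
\end{proof}

We shall also use the fact that the exact sequence
$$
 0\to\pi_4(B\mathrm{PL})\to\pi_4(B\TOP)\stackrel{\De}{\longrightarrow}\Z/2\to0
$$
splits. It can be restated as follows.

\begin{proposition}\cite{HsiangWall}\label{xi}
There is a topological bundle $\xi$ over $S^4$, with Euclidean fibres, such that
$\De(\xi)\neq0$ and $\xi\oplus\xi$ is stably trivial.
\end{proposition}

\section{Virtual cohomology classes}

This section contains the group theoretic part of the proof. We first record the
formal properties of the classes that survive in finite covers. We then exhibit
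such a class on a congruence subgroup, and we use it to produce a surviving
Bockstein.

\subsection{The virtual cohomology}

\begin{definition}
For a group $G$ and a finite abelian group $F$ with trivial action, the
{\it virtual cohomology} of $G$ is
$$
 \vH^q(G,F)=\varinjlim\,\cohom^q(G',F)\,,
$$
where $G'$ runs over the subgroups of finite index of $G$.
\end{definition}

These groups are functorial for all homomorphisms, and Bockstein sequences pass
to the limit. If $G$ is the fundamental group of the closed aspherical manifold
$M$, then $\vH^*(G,F)$ is the \v Cech cohomology of $\Si_M$. A homomorphism to
$F$ vanishes on its kernel, so that $\vH^1(G,F)=0$. We therefore have an exact
sequence
\begin{equation}\label{bock}
 0\to\vH^2(G,\Z/2)\stackrel{\iota}{\to}\vH^2(G,\Z/4)\stackrel{\rho}{\to}
 \vH^2(G,\Z/2)\stackrel{\Sq}{\longrightarrow}\vH^3(G,\Z/2)\,,
\end{equation}
in which $\iota\circ\rho$ is the multiplication by $2$.

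\begin{proposition}\label{kunneth}
Let $G$ and $H$ be groups with finite classifying spaces.
\begin{enumerate}
\item $\vH^*(G\times H,\Z/2)=\vH^*(G,\Z/2)\otimes\vH^*(H,\Z/2)$.
\item The projections induce an isomorphism
$$\vH^2(G,\Z/4)\oplus\vH^2(H,\Z/4)\cong\vH^2(G\times H,\Z/4)\,.$$
\item If $f,f':H\to G$ are homomorphisms with commuting images, then
$(ff')^*=f^*+f'^*$ on $\vH^2(G,\Z/4)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Products of subgroups of finite index are cofinal, so (1) follows from the
K\"unneth formula. Since $\vH^1$ vanishes, (1) has no mixed terms in degrees $2$
and $3$. We get (2) by applying the five lemma to (\ref{bock}). For (3), apply
(2) to the pull-back under the homomorphism $(g,g')\mapsto f(g)f'(g')$ from
$H\times H$ to $G$, and restrict to the diagonal.
\end{proof}

\subsection{The congruence subgroups}

Let $R=\Z[1/2]$. For $N\geq2$ and for an odd integer $m\geq3$, we set
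$$
 \Ga_N(m)=\ker\big(\SL_N(R)\to\SL_N(\Z/m)\big)\,.
$$
The reduction map is onto. The following classical results will be used.
\begin{itemize}
\item The group $\Ga_N(m)$ is torsion free and has a finite classifying space
\cite{BorelSerre}.
\item The group $\SL_2(R)$ is an amalgam of two copies of $\SL_2(\Z)$ along a
subgroup of finite index \cite[II.1.4]{Trees}. Hence its torsion free subgroups
of finite index have finite classifying spaces of dimension $2$.
\item Every subgroup of finite index of $\SL_N(R)$ contains some $\Ga_N(m)$. This
is the congruence subgroup property, see \cite{SerreCSP} for $N=2$ and
\cite{BMS} for $N\geq3$.
\end{itemize}

The next statement is a simple instance of the phenomenon studied in
\cite{Hill}.

\begin{proposition}\label{classc}
The group $\vH^2(\Ga_2(3),\Z/2)$ is not zero.
\end{proposition}

\begin{proof}
Let $m$ run over the odd multiples of $15$, ordered by divisibility, and write
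$m=5^am'$ with $m'$ prime to $5$. Put
$$
 D(m)=\{g\in\SL_2(R)\,;\ g\equiv1\bmod m',\ g\equiv\pm1\bmod 5^a\}\,.
$$
This group lies in $\Ga_2(3)$, so $\cohom^3(D(m),\Z/2)=0$. The sign defines a
surjection $\chi:D(m)\to\Z/2$ with kernel $\Ga_2(m)$, and these surjections are
compatible with restriction. Let $L^q$ be the direct limit of the groups
$\cohom^q(D(m),\Z/2)$. Then $\chi$ is a non-zero element of $L^1$, and $L^3=0$.
By the congruence subgroup property, the limit of the Gysin sequences of the
double covers gives exact sequences
$$
 \vH^q(\Ga_2(3),\Z/2)\longrightarrow L^q\stackrel{\cup\chi}{\longrightarrow}
 L^{q+1}\,.
$$
For $q=1$ the first group vanishes, so $\chi^2\neq0$. For $q=2$ we see that
$\chi^2$ comes from $\vH^2(\Ga_2(3),\Z/2)$.
\end{proof}

We fix once and for all an odd multiple $m_0$ of $3$ and a class
$c\in\cohom^2(\Ga_2(m_0),\Z/2)$ whose image in virtual cohomology is not zero.
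We put
$$
 C=\Ga_2(m_0)\,,\qquad A=\Ga_8(m_0)\,,
$$
and we let $\delta:C\to A$ be the block diagonal embedding
$g\mapsto\operatorname{diag}(g,g,g,g)$. The argument with affine subgroups in the
following proof goes back to D. Quillen \cite{Quillen}. Much more general
stability results for congruence subgroups can be found in
\cite{Charney,CalegariEmerton}.

\begin{proposition}\label{cone}
The map $\delta^*:\vH^2(A,\Z/4)\to\vH^2(C,\Z/4)$ is zero.
\end{proposition}

\begin{proof}
Let $i_1,\dots,i_4:C\to A$ be the embeddings given by the four diagonal blocks.
By Proposition \ref{kunneth}, we have $\delta^*=i_1^*+i_2^*+i_3^*+i_4^*$. It
suffices to show that these four maps are equal. Any virtual class is
represented by some $x\in\cohom^2(\Ga_8(m),\Z/4)$, where $m$ is an odd multiple
of $m_0$.

Given $R$-linear maps $\alpha:R^2\to R^8$ and $\lambda:R^8\to R^2$ such that
$\lambda\alpha=1$, the formula
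$$
 h_{\alpha,\lambda}(g)=1+\alpha(g-1)\lambda
$$
defines an embedding of $\Ga_2(m)$ in $\Ga_8(m)$. We claim that
$h_{\alpha,\lambda}^*x$ does not depend on $\lambda$. Indeed, consider the
subgroup
$$
 U=\{1+\alpha\nu\,;\ \nu:R^8\to R^2,\ \nu\alpha=0,\ \nu\equiv0\bmod m\}
$$
of $\Ga_8(m)$. It is isomorphic to the additive group $(mR)^{12}$. It is
normalized by the image of $h_{\alpha,\lambda}$ and meets this image trivially.
If $\lambda'\alpha=1$, then
$$
 h_{\alpha,\lambda'}(g)=\big(1+\alpha(g-1)(\lambda'-\lambda)\big)\,
 h_{\alpha,\lambda}(g)\,,
$$
and the first factor belongs to $U$. Thus $h_{\alpha,\lambda}$ and
$h_{\alpha,\lambda'}$ are two sections of the projection
$U\rtimes\Ga_2(m)\to\Ga_2(m)$, where the semi-direct product is a subgroup of
$\Ga_8(m)$. Now $U$ is a $\Z[1/2]$-module, so $\cohom^q(U,\Z/4)=0$ for $q>0$. The
projection is therefore an isomorphism in cohomology with coefficients in $\Z/4$,
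and its two sections induce the same map. This proves the claim. The transposed
argument shows that $h_{\alpha,\lambda}^*x$ does not change when $\alpha$ varies
and $\lambda$ is fixed.

Let $\alpha_j$ and $\lambda_j$ be the inclusion of the $j$-th block and the
projection onto it, so that $i_j=h_{\alpha_j,\lambda_j}$. For $j\neq1$, the chain
of pairs
$$
 (\alpha_1,\lambda_1),\quad(\alpha_1+\alpha_j,\lambda_1),\quad
 (\alpha_1+\alpha_j,\lambda_j),\quad(\alpha_j,\lambda_j)
$$
changes one entry at a time. Hence $i_1^*x=i_j^*x$ on $\Ga_2(m)$.
\end{proof}

\subsection{A surviving Bockstein}

Define three embeddings of $C$ in $C^3$ by
$$
 d_1(g)=(1,g,g)\,,\qquad d_2(g)=(g,1,g)\,,\qquad d_3(g)=(g,g,1)\,.
$$
Let $\La$ be obtained from $C^3$ by amalgamating three copies $A_1,A_2,A_3$ of
$A$, where $d_k(g)$ is identified with $\delta(g)\in A_k$. It is the fundamental
group of a tree of groups with one central vertex and three leaves, and it has a
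finite classifying space. On a power of $C$, we denote by $c_j$ the pull-back of
$c$ by the $j$-th projection.

\begin{theorem}\label{bockstein}
Let $u\in\cohom^4(\La\times C,\Z/2)$ be a class whose restriction to
$C^4=C^3\times C$ is $(c_1+c_2+c_3)\,c_4$. Then $\Sq u$ is non-zero on every
subgroup of finite index of $\La\times C$.
\end{theorem}

\begin{proof}
We work in virtual cohomology. Choose a linear form $\ell$ on $\vH^2(C,\Z/2)$
with $\ell(c)=1$, and extend it by zero in the other degrees. By Proposition
\ref{kunneth}, it induces a map
$$
 1\otimes\ell:\vH^q(\La\times C,\Z/2)\longrightarrow\vH^{q-2}(\La,\Z/2)\,.
$$
This map commutes with $\Sq$, because $\vH^*(C,\Z/2)$ is concentrated in degrees
$0$ and $2$. The class $v=(1\otimes\ell)u$ restricts to $c_1+c_2+c_3$ on $C^3$.

Assume that $\Sq u$ vanishes in virtual cohomology. Then $\Sq v=0$, and
(\ref{bock}) provides $x\in\vH^2(\La,\Z/4)$ with $\rho(x)=v$. By Proposition
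\ref{kunneth}, the restriction of $x$ to $C^3$ is the sum of the pull-backs of
three classes $x_1,x_2,x_3\in\vH^2(C,\Z/4)$, and we have $\rho(x_j)=c$. As a map
to $\La$, the homomorphism $d_k$ factors through $\delta:C\to A_k$. Proposition
\ref{cone} then gives $d_k^*x=0$ for $k=1,2,3$, that is
$$
 x_2+x_3=x_1+x_3=x_1+x_2=0\,.
$$
Hence $\iota(c)=2x_1=0$. Since $\iota$ is injective, this contradicts the choice
of $c$.
\end{proof}

\section{The reflection trick}

We now recall how M. Davis turns a manifold with boundary into a closed one
\cite{Davis}, \cite[Chapter 11]{DavisBook}. We include the argument, since our
triangulations are not combinatorial and since we must keep track of residual
finiteness.

\begin{proposition}\label{reflection}
Let $W$ be a compact connected aspherical $n$-manifold with residually finite
fundamental group, whose boundary is non-empty and triangulable. Then $W$ is a
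retract of a closed connected aspherical $n$-manifold $\mathcal D(W)\supset W$
with residually finite fundamental group. If $W$ is triangulable, then
$\mathcal D(W)$ can be chosen triangulable.
\end{proposition}

\begin{proof}
Triangulate $\pa W$ by a flag complex $L$, for instance a barycentric
subdivision. Let $S$ be its set of vertices and let $(t_s)_{s\in S}$ be the
barycentric coordinates. The {\it mirror} of $s$ is the subset $W_s$ of $\pa W$
on which $t_s$ is maximal among the coordinates. We set
$$
 \mathcal D(W)=\big((\Z/2)^S\times W\big)/\sim\,,
$$
where $(g,x)\sim(g',x)$ when $g-g'$ lies in the span of $\{s\,;\ x\in W_s\}$. The
second projection is a retraction onto $W=\{0\}\times W$. If $L$ comes from a
triangulation of $W$, then the mirrors are subcomplexes of the barycentric
subdivision, and $\mathcal D(W)$ is triangulated.

Let $x\in\pa W$, and let $\sigma$ be the simplex spanned by the vertices $s$ with
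$x\in W_s$. Let $O$ be the subset of $\pa W$ on which the coordinates indexed by
$\sigma$ are equal to each other and larger than the remaining ones. Near $x$,
the space $\pa W$ is the product $(\R^\sigma/\R)\times O$, where $\R$ is the
diagonal. If $r$ is a collar coordinate, the map
$(t,r)\mapsto(r+\max t-t_s)_{s\in\sigma}$ identifies $W$ locally with
$[0,\infty)^\sigma\times O$, and it takes the mirrors to the coordinate
hyperplanes. Hence $\mathcal D(W)$ is locally $\R^\sigma\times O$, that is,
locally $\pa W\times\R$. It is therefore a closed manifold.

Put $\pi=\pi_1W$, and let $\widetilde L$ be the inverse image of $L$ in the
universal cover $\widetilde W$. It is a flag complex. Let $\cW(\widetilde L)$ be
the right-angled Coxeter group of its $1$-skeleton. Gluing copies of
$\widetilde W$ indexed by $\cW(\widetilde L)$ along their mirrors gives a
covering space of $\mathcal D(W)$. Its group of deck transformations is the
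kernel of the natural map $\cW(\widetilde L)\rtimes\pi\to(\Z/2)^S$. When the
copies are ordered by word length, each new one is attached along the union of
the mirrors of the vertices of a simplex \cite{Davis}, and such a union is
contractible. So this covering space is contractible. Thus $\mathcal D(W)$ is
aspherical and its fundamental group is a subgroup of
$\cW(\widetilde L)\rtimes\pi$.

It remains to see that this semi-direct product is residually finite. An element
with non-trivial image in $\pi$ survives in a finite quotient of $\pi$. Let
$w\neq1$ belong to $\cW(\widetilde L)$, and let $S_0$ be a finite set of vertices
in terms of which $w$ can be written. Only finitely many $\gamma\neq1$ in $\pi$
take some vertex of $S_0$ to a vertex that is equal or adjacent to one of $S_0$.
Choose a normal subgroup $\pi'$ of finite index which avoids these elements. Then
$S_0$ spans the same graph in $\widetilde L$ and in $\widetilde L/\pi'$, so $w$
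survives in $\cW(\widetilde L/\pi')\rtimes(\pi/\pi')$. This last group is a
finite extension of a finitely generated Coxeter group, and hence it is
residually finite.
\end{proof}

\section{The aspherical block}

Our next task is to realize the class of Theorem \ref{bockstein} on a manifold
$W$ to which Proposition \ref{reflection} applies. An ordinary thickening of the
classifying space of $\La\times C$ in high codimension will not do, because its
boundary inherits the obstruction. We shall rather close up the central vertex
first, and then attach the three leaves to three different boundary components.
As in \cite{DFL}, the pieces are triangulable, but their triangulations do not
match.

\subsection{The construction}

Let $B$ be a finite $2$-dimensional simplicial classifying space of $C$, with a
base vertex, and put $X=B^4$. For $k=1,2,3$, let $E_k\subset X$ be the image of
$B\times B$ under the map $(x,y)\mapsto(d_k(x),y)$, where the base vertex plays
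the role of $1$ in the formula for $d_k$. It is a retract of $X$, and a
subcomplex for the standard triangulation of a product.

Since $B$ has dimension $2$, the class $c$ is the reduction of an integral class
$\tilde c$. By the Hopf theorem, there is a map $f:B\times B\to S^4$ which pulls
the generator back to $\tilde c\times\tilde c$. Let $p_j:X\to B\times B$ be the
projection on the factors $j$ and $4$. With $\xi$ as in Proposition \ref{xi},
consider the bundle
$$
 \eta=p_1^*f^*\xi\oplus p_2^*f^*\xi\oplus p_3^*f^*\xi
$$
over $X$. Its Kirby--Siebenmann class is
\begin{equation}\label{deltaeta}
 \De(\eta)=(c_1+c_2+c_3)\,c_4\,,
\end{equation}
which is the reduction of an integral class. Over $E_k$, two of the summands add
up to $f^*(\xi\oplus\xi)$. The third one is trivial, since every map from $B$ to
$S^4$ is null-homotopic. After adding a trivial summand to $\eta$, we may thus
assume that $\eta$ is trivial over each $E_k$. Let $b-1$ be its rank.

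For a large integer $a$, embed $X$ in $\R^a$ with a regular neighbourhood $T$,
and extend $\eta$ to $T$. Let $T_k$ be a regular neighbourhood of $E_k$ in the
interior of $T$. Take the one-point compactification of each fibre of $\eta$, and
then the cone on it. We obtain a bundle $W_0\to T$ whose fibre is the disc $D^b$,
and which is trivial over each $T_k$. The zero section of $\eta$ sits in the
interior of the cones with normal bundle $\eta\oplus\R$, and $T$ is
parallelizable. So $W_0$ is a compact manifold, homotopy equivalent to $X$, with
$\De(W_0)=\De(\eta)$. It is triangulable by Theorem \ref{GSM}. Proposition
\ref{reflection} now gives a closed triangulable aspherical manifold
$$
 M_0=\mathcal D(W_0)
$$
which retracts onto $W_0$ and has residually finite fundamental group. We put
$n=a+b+2$. By increasing $a$, we can give $n$ any sufficiently large value.

Let $P$ be a pair of pants, with boundary circles $\pa_1P,\pa_2P,\pa_3P$, and
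choose an arc $J_k$ in $\pa_kP$. Using the trivialization of $W_0$ over $T_k$, we
set
$$
 N_k=T_k\times\tfrac12D^b\times J_k\ \subset\ M_0\times\pa_kP\,.
$$
We may also regard $N_k$ as a regular neighbourhood of $E_k$ in $\R^{n-1}$. Let
$K_k$ be a finite simplicial classifying space of $A\times C$ which contains
$E_k$ as a subcomplex, the inclusion inducing $\delta\times\mathrm{id}$. A
mapping cylinder provides such a complex, independently of $a$. We take
$n>2\dim K_k$. By general position \cite{RS}, the embedding of $E_k$ in
$\R^{n-1}$ extends to a PL embedding of $K_k$ in the half-space
$\R^{n-1}\times[0,\infty)$, meeting $\R^{n-1}$ only along $E_k$. Let $V_k$ be a
regular neighbourhood of $K_k$ in this half-space such that
$V_k\cap\R^{n-1}=N_k$. Finally, we define
$$
 W=(M_0\times P)\cup V_1\cup V_2\cup V_3\,,
$$
where $V_k$ is glued along $N_k$.

This is a compact connected topological $n$-manifold. It is a tree of aspherical
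spaces glued along $\pi_1$-injective aspherical subspaces, and so it is
aspherical. After joining the arcs $J_k$ by a tripod in $P$, we see that $\pi_1W$
is the fundamental group of the following tree of groups:
\begin{itemize}
\item The central group is $G=\pi_1M_0\times\pi_1P$. It is residually finite and
contains $C^4=\pi_1X$ as a retract.
\item There are three leaves $A_k\times C$.
\item The edge group $C\times C$ of the $k$-th leaf is embedded in $C^4\subset G$
by $d_k\times\mathrm{id}$, and in $A_k\times C$ by $\delta\times\mathrm{id}$.
\end{itemize}
Replacing $G$ by $C^4$ in this description gives $\La\times C$. We thus get a
homomorphism
\begin{equation}\label{phi}
 \varphi:\La\times C\longrightarrow\pi_1W\,.
\end{equation}

\subsection{The boundary and the fundamental group}

\begin{proposition}\label{boundary}
The closed manifold $\pa W$ is triangulable.
\end{proposition}

\begin{proof}
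The boundary of $W$ lies in the union of the three disjoint subspaces
$$
 Z_k=(M_0\times\pa_kP)\cup_{N_k}V_k\,.
$$
By Theorem \ref{GSM}, it is enough to check that $\beta\De(W)$ vanishes on each
$Z_k$. It vanishes on $M_0\times\pa_kP$, which is triangulable, and on $V_k$,
which is a PL manifold. On the other hand, $M_0$ retracts onto $W_0\simeq X$, and
$X$ retracts onto $E_k\simeq N_k$. Hence the restriction map
$$
 \cohom^4(M_0\times\pa_kP,\ker\mu)\longrightarrow\cohom^4(N_k,\ker\mu)
$$
is onto. The Mayer--Vietoris sequence then shows that
$$
 \cohom^5(Z_k,\ker\mu)\longrightarrow
 \cohom^5(M_0\times\pa_kP,\ker\mu)\oplus\cohom^5(V_k,\ker\mu)
$$
is injective, and the result follows.
\end{proof}

\begin{proposition}\label{rf}
The group $\pi_1W$ is residually finite.
\end{proposition}

\begin{proof}
Let $w\neq1$ be an element of $\pi_1W$. We write it as a reduced word
$g_0a_1g_1\cdots a_rg_r$. This means that the $g_i$ belong to $G$, that $a_i$
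belongs to some leaf $A_{k_i}\times C$ but not to its edge group, that $g_i$ lies
outside this edge group whenever $k_i=k_{i+1}$, and that $g_0\neq1$ if $r=0$. In
any tree of groups of this shape, a reduced word represents a non-trivial element
\cite{Trees}.

The edge groups are retracts of the residually finite group $G$, and so they are
closed in its profinite topology. Hence there is a normal subgroup $G_1$ of
finite index such that the conditions on the $g_i$ still hold in $G/G_1$.

The subgroup $\delta(C)$ of $A$ consists of the block diagonal matrices with four
equal blocks, and so it is cut out by linear equations. For each $i$, one of
these equations fails for $a_i$, and it still fails modulo any sufficiently
divisible odd integer $m$. We choose such an $m$, multiple of $m_0$. By the
congruence subgroup property, we may also assume that $G_1$ contains
$\Ga_2(m)^4$. Let $G_2$ be the intersection of $G_1$ with the inverse image of
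$\Ga_2(m)^4$ under the retraction $G\to C^4$. It is normal of finite index in
$G$, and
$$
 G_2\cap C^4=\Ga_2(m)^4\,.
$$
Consequently $G_2$ meets each edge group in $\Ga_2(m)\times\Ga_2(m)$. The same is
true of the subgroup $\Ga_8(m)\times\Ga_2(m)$ of each leaf. Dividing out these
subgroups, we map $\pi_1W$ to the fundamental group of a finite tree of finite
groups, in which our word is still reduced. That group is virtually free
\cite{Trees}, hence residually finite, and so $w$ survives in a finite quotient.
\end{proof}

\section{Proof of the Verjovsky conjecture}

All the ingredients are now available, and we begin with the statement about
finite covers.

\begin{theorem}\label{main}
For every sufficiently large integer $n$, there is a closed aspherical
topological $n$-manifold $M$ with residually finite fundamental group such that
$$
 \Sq\De(M')\neq0
$$
for every finite cover $M'$ of $M$. In particular, no finite cover of $M$ is
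homotopy equivalent to a closed triangulable manifold.
\end{theorem}

\begin{proof}
By Propositions \ref{boundary} and \ref{rf}, we can apply Proposition
\ref{reflection} to the manifold $W$ of the previous section. Let
$M=\mathcal D(W)$. It is closed and aspherical, with residually finite
fundamental group.

We view $\De(M)$ as a class in $\cohom^4(\pi_1M,\Z/2)$, and we denote by $u$ its
pull-back under the composition
$$
 \La\times C\stackrel{\varphi}{\longrightarrow}\pi_1W\longrightarrow\pi_1M\,,
$$
where $\varphi$ is given by (\ref{phi}). The restriction of this homomorphism to
$C^4$ is induced by the inclusions
$$
 X\subset W_0\subset M_0\times\{\mathrm{pt}\}\subset W\subset M\,.
$$
The class $\De(M)$ restricts successively to $\De(W)$, $\De(M_0)$, $\De(W_0)$ and
$\De(\eta)$. According to (\ref{deltaeta}), the restriction of $u$ to $C^4$ is
therefore $(c_1+c_2+c_3)\,c_4$.

Let $M'$ be a connected finite cover of $M$. The inverse image of $\pi_1M'$ has
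finite index in $\La\times C$, and on this subgroup $\Sq\De(M')$ pulls back to
$\Sq u$. Theorem \ref{bockstein} then shows that $\Sq\De(M')\neq0$. The last
assertion follows from Proposition \ref{homotopy} and Theorem \ref{GSM}.
\end{proof}

We finally pass to the inverse limit, which settles Conjecture \ref{conjecture}.

\begin{theorem}\label{solenoid}
Let $M$ be as in Theorem \ref{main}. Then the solenoid $\Si_M$ has no
differentiable structure. Moreover, it is not homeomorphic to an inverse limit of
finite covers of any closed triangulable manifold.
\end{theorem}

\begin{proof}
A compact solenoidal manifold $\Si$ has a tangent microbundle. It is the germ,
along the diagonal, of the set of pairs of points lying in a common plaque. The
plaques of a chart are its connected components, so this microbundle only depends
on the topology of $\Si$. It is classified by a map to $B\TOP$ \cite{Holm}, and
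we get a topological invariant
$$
 \De(\Si)\in\check{\cohom}{}^4(\Si,\Z/2)
$$
in \v Cech cohomology. If $\Si$ is an inverse limit of finite covers of a closed
manifold $Y$, then the projection $\Si\to Y$ is a homeomorphism on small plaques,
and $\De(\Si)$ is the pull-back of $\De(Y)$. By continuity of \v Cech cohomology
and Theorem \ref{main}, we obtain
$$
 \Sq\De(\Si_M)\neq0\,.
$$

If $\Si_M$ were an inverse limit of finite covers of a closed triangulable
manifold, this class would vanish by Theorem \ref{GSM}. If $\Si_M$ had a
differentiable structure, the exponential map of a leafwise Riemannian metric
would identify its tangent microbundle with a vector bundle, and we would have
$\De(\Si_M)=0$. Both cases are excluded, which finishes the proof.
\end{proof}

\end{document}
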